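\documentclass[12pt,a4paper]{amsart}

\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{amsmath}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}

\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\id}{\mathrm{id}}

\title[Exotic Lipschitz equivalences of complex singularities]
{Bi-Lipschitz equivalent complex singularities\\
need not be subanalytically bi-Lipschitz equivalent}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{document}

\begin{abstract}
Complex analytic germs can be classified up to arbitrary bi-Lipschitz
homeomorphisms or up to subanalytic ones, and for curves the outcome is the
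same. We show that the two classifications differ in every dimension
$n\ge 3$. More precisely, we construct arbitrarily many normal isolated
singularities of dimension $n$ which are bi-Lipschitz homeomorphic and also
semialgebraically homeomorphic, while no bi-Lipschitz homeomorphism between
two of them is definable in any o-minimal structure. They are distinguished by
the smooth structure of a $4$-manifold, which occurs as the cross-section of a
horn. Threefolds are treated first, and higher dimensions in \S 7.
\end{abstract}

\maketitle

\section{Introduction}\label{introduction}

We begin with the equivalence relations to be compared. A map is called
\emph{definable} if it is definable in some o-minimal structure on the real
field. Semialgebraic maps and germs of continuous subanalytic maps are
definable.

\begin{defn}\label{equivalences}
Two set-germs $(X,0)$ and $(X',0)$ in Euclidean spaces are \emph{bi-Lipschitz
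equivalent} if there is a homeomorphism $h:(X,0)\to(X',0)$ such that $h$ and
$h^{-1}$ are Lipschitz. They are \emph{definably bi-Lipschitz equivalent} if
$h$ can be chosen definable.
\end{defn}

Unless otherwise stated we use the \emph{outer} metric, which is the
restriction of the Euclidean distance. The \emph{inner} metric is given by the
lengths of paths in the set.

A bi-Lipschitz map may oscillate along a horn, with period comparable to the
width of the horn. A definable map cannot.

\begin{example}\label{oscillation}
The function $t^2\sin(1/t)$ is Lipschitz near $0$. Hence
$h(y,t)=(y+t^2\sin(1/t),\,t)$ is a bi-Lipschitz homeomorphism of $(\R^2,0)$.
The image of the $t$-axis crosses the horn $\{|y|\le t^2\}$ infinitely often,
so $h$ is not definable.
\end{example}

One may ask whether such maps make more germs equivalent. For complex curves
they do not, by the work of Pham--Teissier \cite{phamteissier}, Fernandes
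\cite{fernandes} and Neumann--Pichon \cite{neumannpichon}. For real polyhedra
they do, as the following result shows.

\begin{thm}[Koike, Loi, Paunescu and Shiota, Theorem 3.1 in \cite{klps}]
\label{polyhedra}
There are compact polyhedra $A_1,A_2$ in some $\R^n$ such that the germs of
$(\R^n,A_1)$ and $(\R^n,A_2)$ at $0$ are bi-Lipschitz homeomorphic but not
definably homeomorphic.
\end{thm}

These polyhedra are cones over manifolds for which the Hauptvermutung fails,
and the obstruction does not involve the metric. Two questions remain.

\vspace{2mm}

(A) Are bi-Lipschitz equivalent \emph{complex analytic} germs always
subanalytically, or at least definably, bi-Lipschitz equivalent?

(B) If two semialgebraic germs are bi-Lipschitz equivalent and
semialgebraically homeomorphic, are they definably bi-Lipschitz equivalent?

\vspace{2mm}

\noindent Question (A) asks whether complex singularities have one Lipschitz
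classification or two. We know of no published answer to either question. Our
main theorem answers both in the negative.

\begin{thm}\label{maintheorem}
Let $n\ge 3$ and $k\ge 2$. There are normal complex algebraic varieties
$X_1,\dots,X_k$ of dimension $n$ in some $\C^\ell$, containing $0$ and smooth
outside $0$, with the following properties for all $i\ne j$.
\begin{enumerate}
\item Some bi-Lipschitz homeomorphism of $(\C^\ell,0)$ carries $(X_i,0)$ onto
$(X_j,0)$.
\item The links of $X_i$ and $X_j$ are diffeomorphic, and some semialgebraic
homeomorphism of $(\C^\ell,0)$ carries $(X_i,0)$ onto $(X_j,0)$.
\item No definable homeomorphism $(X_i,0)\to(X_j,0)$ is bi-Lipschitz, either
for the outer or for the inner metrics.
\end{enumerate}
\end{thm}

The examples are built from projective surfaces which are homeomorphic but not
diffeomorphic. Cones over such surfaces are not suitable, since even
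non-homeomorphic surfaces can have semialgebraically bi-Lipschitz equivalent
cones \cite{cones}; see also \cite{bfsv}. We use a branched double cover of the
cone instead. Let $S\subset\PP^N$ be a smooth surface, with homogeneous
coordinates $(y,w)\in\C^N\times\C$, and let $D=S\cap\{w=0\}$ be a smooth
hyperplane section. Let $C\subset\C^N\times\C$ be the affine cone over $S$, and
set
\begin{equation}\label{defX}
X(S,D):=\{(y,t)\in\C^N\times\C \mid (y,t^2)\in C\}.
\end{equation}
This threefold contains a horn around the $t$-axis, whose cross-section is
$S\setminus D$. For \emph{admissible} pairs $(S,D)$ (Definition
\ref{admissible}) we first prove the following.

\begin{thm}\label{threefolds}
Let $(S,D)$ and $(S',D')$ be admissible pairs.
\begin{enumerate}
\item If $S$ and $S'$ have the same $b^+$ and $b^-$, and $D$ and $D'$ have the
same degree and genus, then the germs of $X(S,D)$ and $X(S',D')$ at $0$ are
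bi-Lipschitz equivalent and semialgebraically homeomorphic.
\item If these germs are definably bi-Lipschitz equivalent, for the outer or
the inner metrics, then $S$ and $S'$ are diffeomorphic.
\end{enumerate}
\end{thm}

Three facts lie behind this theorem.

\vspace{2mm}

(a) The cross-sections become diffeomorphic after multiplication by a circle.
This diffeomorphism can be repeated periodically along the horn, as in Example
\ref{oscillation}.

(b) A bi-Lipschitz homeomorphism must carry the horn into the horn.

(c) A definable bi-Lipschitz homeomorphism has rescaled limits along the horn,
and in the limit the direction of the axis can be cancelled.

\vspace{2mm}

\noindent The use of manifolds which become diffeomorphic after stabilisation
goes back to Milnor \cite{milnor}. Fact (b) is in the spirit of the invariance
of horn-like neighbourhoods in \cite{klps}. Rescaled limits of bi-Lipschitz
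maps at a fixed point are used in \cite{berniglytchak}, \cite[\S 3]{klps} and
\cite{sampaio}; here the centre of rescaling moves along an arc.

In \S 2 we collect what we need about definable sets. The pairs $(S,D)$ are
constructed in \S 3, and the metric of $X(S,D)$ is described in \S 4. We prove
Theorem \ref{threefolds} (1) in \S 5 and Theorem \ref{threefolds} (2) in \S 6.
In \S 7 we pass to normal varieties of any dimension $n\ge3$ and to ambient
homeomorphisms. Our examples leave Question (A) open for surfaces and for
hypersurfaces.

\section{Definable sets and triangulations}\label{ominimal}

We refer to \cite{dries} for o-minimal structures. We use the following facts.

\vspace{2mm}

(1) \emph{Monotonicity} \cite[Chapters 3 and 7]{dries}. A definable function
of one variable is piecewise $C^1$ and piecewise monotone. In particular, if it
is bounded then it has one-sided limits everywhere, including at infinity. A
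pointwise limit of a definable one-parameter family of maps is definable.

(2) \emph{Definable Hauptvermutung} (Shiota \cite[Corollary III.1.4]{shiota}).
Definably homeomorphic compact polyhedra are PL homeomorphic.

\vspace{2mm}

In order to apply (2) to smooth structures, we compare semialgebraic
triangulations with smooth (Whitehead) triangulations.

\begin{lem}\label{whitehead}
Let $F\subset\R^a$ be a Nash submanifold, and let $\rho$ be a polynomial such
that $0$ is a regular value of $\rho|_F$ and $M=F\cap\{\rho\ge0\}$ is compact
and connected. Then the polyhedron $P$ of a Whitehead triangulation of $M$ is
semialgebraically homeomorphic to $M$.
\end{lem}

\begin{proof}
The set $W=\{(u,z)\in F\times\R\mid z^2=\rho(u)\}$ is a closed Nash manifold,
symmetric under $z\mapsto-z$. Its half $W^+=W\cap\{z\ge0\}$ is diffeomorphic to
$M$, and the projection $W^+\to M$ is a semialgebraic homeomorphism. Take a
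Whitehead triangulation $P\to W^+$, and extend it by symmetry to a Whitehead
triangulation $f$ of $W$ by the double of $P$.

Let $g$ be the secant approximation of $f$ on a suitable fine symmetric
subdivision, and let $\pi$ be the nearest point retraction onto $W$. Then
$\pi\circ g$ is $C^1$ close to $f$ on each simplex, so it is a homeomorphism
onto $W$ \cite[\S\S 8--9]{munkres}. It is semialgebraic and commutes with the
symmetry. Hence it carries the fixed set $\partial P$ onto $W\cap\{z=0\}$, and
therefore it carries $P$ onto $W^+$.
\end{proof}

We write $f\lesssim g$ if $f\le cg$ for a constant $c$, and $f\approx g$ if
$f\lesssim g\lesssim f$. The open ball of centre $p$ and radius $\delta$ is
denoted by $B(p,\delta)$.

\section{Homeomorphic pairs need not be diffeomorphic}\label{surfaces}

\begin{defn}\label{admissible}
Let $S$ be a simply connected smooth complex projective surface, and let
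$D\subset S$ be a smooth very ample curve of genus $g(D)\ge2$. The pair $(S,D)$
is \emph{admissible} if $b^+(S)\ge2$, $b^-(S)\ge2$, and $S$ contains smooth
rational curves $E_1,E_2$ of self-intersection $-1$ with $D\cdot E_1=1$ and
$D\cdot E_2=2$. Its \emph{numerical type} is $(b^+(S),b^-(S),D^2,g(D))$.
\end{defn}

\begin{lem}\label{complement}
If $(S,D)$ is admissible, then $S\setminus D$ is simply connected and
$H_2(S\setminus D;\Z)\ne0$.
\end{lem}

\begin{proof}
Since $S$ is simply connected and $D$ is connected, $\pi_1(S\setminus D)$ is
normally generated by a meridian of $D$. The sphere $E_1$ meets $D$
transversally in one point, so this meridian bounds a disc in
$E_1\setminus D$. The second assertion follows from $b_2(S)\ge2$ and the exact
sequence $H_2(S\setminus D)\to H_2(S)\to H_2(S,S\setminus D)=\Z$.
\end{proof}

\begin{prop}\label{pairs}
Let $(S,D)$ and $(S',D')$ be admissible pairs of the same numerical type. Then
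there is a homeomorphism $(S,D)\to(S',D')$ which preserves the orientations of
the surfaces and of the curves.
\end{prop}

\begin{proof}
We use three known results.

\vspace{2mm}

(Wall \cite{wall}.) \emph{If a unimodular symmetric form has $b^+\ge2$ and
$b^-\ge2$, then its isometry group is transitive on the primitive
non-characteristic vectors of a given square.}

(Freedman; see \cite[Theorem 10.1]{freedmanquinn}.) \emph{Every isometry
between the intersection forms of two closed simply connected oriented smooth
$4$-manifolds is induced by an orientation preserving homeomorphism.}

(Sunukjian \cite[\S 6]{sunukjian}; see also Boyer \cite{boyer}.) \emph{In a
closed simply connected $4$-manifold, two homologous locally flat closed
connected oriented surfaces of the same genus, both with simply connected
complement, are topologically ambient isotopic.}

\vspace{2mm}

The intersection forms of $S$ and $S'$ are odd and indefinite, with the same
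$b^\pm$. Hence they are isometric. The class $[D]$ is primitive because
$D\cdot E_1=1$. It is not characteristic because
$D\cdot E_2\not\equiv E_2^2 \pmod 2$. The same holds for $[D']$. By the first
two results there is an orientation preserving homeomorphism $S\to S'$ sending
$[D]$ to $[D']$. By the third result and Lemma \ref{complement}, after an
isotopy it sends $D$ onto $D'$. It preserves their orientations since
$[D']\neq-[D']$.
\end{proof}

We shall obtain admissible pairs by blowing up. The next lemma provides very
ample divisors.

\begin{lem}\label{veryample}
Let $A$ be a very ample divisor on a smooth projective surface $T$. There is a
constant $c$ with the following property. For any positive integers
$\nu_1,\nu_2,\nu_3\le\nu$ there are disjoint subsets $Z_1,Z_2,Z_3\subset T$,
with $\#Z_a=\nu_a$, such that
$$
mA-\sum_{a=1}^3\ \sum_{p\in Z_a}aE_p
$$
is very ample on the blow-up of $T$ at $Z_1\cup Z_2\cup Z_3$ for every
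$m\ge c\sqrt\nu$. Here $E_p$ is the exceptional curve over $p$.
\end{lem}

\begin{proof}
Write $\nu_a=l^2A^2+r$ with $l\ge0$ and $0\le r<(2l+1)A^2$. Let $Z_a$ consist
of the intersection of two general members of $|lA|$ (empty if $l=0$) and $r$
further general points. Its ideal sheaf $\mathcal I_a$ is the product of the
ideal sheaves of these pieces. Hence $\mathcal I_a((l+r)A)$ is globally
generated. Therefore, for
$\mathcal I=\mathcal I_1\mathcal I_2^2\mathcal I_3^3$, the sheaf
$\mathcal I(m_0A)$ is globally generated for some $m_0\lesssim\sqrt\nu$.

The blow-up of $\mathcal I$ is the blow-up at $Z_1\cup Z_2\cup Z_3$. The
sections of $\mathcal I(m_0A)$ embed it in a product $T\times\PP^M$, and the
hyperplane class of $\PP^M$ restricts to $m_0A-\sum_a\sum_p aE_p$. Thus the
divisor in the statement is very ample for $m>m_0$.
\end{proof}

\begin{prop}\label{existence}
For every $k$ there are admissible pairs $(S_j,D_j)$, $1\le j\le k$, of the
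same numerical type, such that no two of the $S_j$ are diffeomorphic.
\end{prop}

\begin{proof}
Let $T_j\subset\PP^1\times\PP^1\times\PP^1$ be a smooth surface of tridegree
$(2,\,2^j+1,\,2^{2k-j}+1)$. It is simply connected by the Lefschetz theorem.
Its canonical bundle $K_j$ is the restriction of
$\mathcal O(0,\,2^j-1,\,2^{2k-j}-1)$. Hence $T_j$ is minimal of general type,
and
$$
p_g(T_j)=4^k,\qquad K_j^2=4(2^j-1)(2^{2k-j}-1).
$$
In particular $b^+(T_j)=2\cdot4^k+1$ does not depend on $j$, while the second
plurigenera $P_2(T_j)=1+4^k+K_j^2$, $1\le j\le k$, are distinct.

Fix a very ample divisor $A_j$ on $T_j$. For a large integer $q$ set
$$
m_j=\Big\lfloor q\Big/\sqrt{A_j^2}\Big\rfloor,\qquad L_j=m_jA_j,\qquad
g_j=1+\tfrac12(L_j^2+K_j\cdot L_j).
$$
Then $K_j\cdot L_j=O(q)$ and $g_j=q^2/2+O(q)$. Let $S_j$ be a blow-up of $T_j$
as in Lemma \ref{veryample}, and let $D_j=L_j-\sum_a\sum_p aE_p$. We have
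\begin{equation}\label{numbers}
\begin{aligned}
b_2(S_j)&=b_2(T_j)+\nu_1+\nu_2+\nu_3,\\
K_{S_j}\cdot D_j&=K_j\cdot L_j+\nu_1+2\nu_2+3\nu_3,\\
g(D_j)&=g_j-\nu_2-3\nu_3.
\end{aligned}
\end{equation}
The matrix of coefficients of $(\nu_1,\nu_2,\nu_3)$ has determinant $-1$, and
the constant terms for different $j$ differ by $O(q)$. So for each $j$ we can
choose $(\nu_1,\nu_2,\nu_3)\in\Z^3$, of size $O(q)$, in such a way that the
right hand sides of \eqref{numbers} do not depend on $j$. Adding one and the
same integer to all the $\nu_a$, we may assume that $q\le\nu_a\lesssim q$.

Since $m_j\approx q$, Lemma \ref{veryample} shows that $D_j$ is very ample for
large $q$. Take $D_j$ to be a smooth member of its linear system. The numbers
$b^\pm(S_j)$, $g(D_j)$ and $D_j^2=2g(D_j)-2-K_{S_j}\cdot D_j$ do not depend on
$j$. We have $g(D_j)\ge2$, because $D_j^2$ and $K_{S_j}\cdot D_j$ are positive.
Thus the pairs are admissible and have the same numerical type.

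For large $q$ the common signature of the $S_j$ is negative, so a
diffeomorphism $S_i\to S_j$ must preserve orientation. By Friedman and Morgan
\cite{friedmanmorgan}, the plurigenera of a projective surface are invariant
under orientation preserving diffeomorphisms. Since $P_2(S_j)=P_2(T_j)$, this
forces $i=j$.
\end{proof}

\section{Metric properties of the horn}\label{horn}

Let $(S,D)$ be admissible. Embed $S$ in $\PP^N$ by the complete linear system
$|D|$, so that $D=S\cap\{w=0\}$. Let $C$ and $X=X(S,D)$ be as in \eqref{defX},
and set
$$
F:=\{u\mid(u,1)\in C\},\qquad \Gamma:=\{v\mid(v,0)\in C\},\qquad
\Sigma:=\Gamma\cap\{|v|=1\}.
$$
Thus $F\cong S\setminus D$ is a closed submanifold of $\C^N$, the set $\Gamma$
is the cone over $D$, and $\Sigma$ is a circle bundle over $D$.

\begin{lem}\label{sigma}
For every sufficiently large $R$ there is a bi-Lipschitz homeomorphism
$$
\{(v,w)\in\Gamma\times\C \mid |v|\ge R|w|\}\longrightarrow
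\{(y,w)\in C \mid |y|\ge R|w|\}
$$
of the form $(v,w)\mapsto(\sigma(v,w),w)$, with $|\sigma(v,w)|=|v|$. It
commutes with multiplication by $\C^*$ and is a diffeomorphism outside $0$.
\end{lem}

\begin{proof}
The hyperplane $\{w=0\}$ is transversal to $S$, so $w|_C$ is a submersion
along $\Gamma\setminus0$. There the radial vector lies in the kernel of $dw$.
Hence the proper map $w:C\cap\{|y|=1\}\to\C$ is a submersion over the disc
$\Delta=\{|w|\le1/R\}$, for large $R$. It is $S^1$-equivariant. Parallel
transport along the radii of $\Delta$, for an $S^1$-invariant connection, gives
an equivariant diffeomorphism $\Sigma\times\Delta\to w^{-1}(\Delta)$ over
$\Delta$. Extend it by positive homogeneity. The extension is bi-Lipschitz,
since it is the cone over a diffeomorphism of compact manifolds with boundary.
\end{proof}

We fix such an $R$; it may be enlarged at any time by restricting $\sigma$.
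The map $v\mapsto\sigma(v,1)$ is a bi-Lipschitz diffeomorphism
\begin{equation}\label{end}
\Gamma\cap\{|v|\ge R\}\longrightarrow F\cap\{|u|\ge R\}.
\end{equation}
Hence $F$ is the union of the compact manifold $M:=F\cap\{|u|\le R\}$ and an
infinite collar on $\partial M\cong\Sigma$. On dividing by $\C^*$ we obtain a
smooth tubular neighbourhood $U\cong(\Sigma\times\Delta)/S^1$ of $D$, and
$S=M\cup U$.

The variety $X$ is invariant under the action
$\lambda\cdot(y,t)=(\lambda^2y,\lambda t)$ of $\C^*$. We have an isomorphism
\begin{equation}\label{coordinates}
F\times\C^*\longrightarrow X\cap\{t\ne0\},\qquad (u,t)\longmapsto(t^2u,t).
\end{equation}
Since $w|_C$ is a submersion along $\Gamma\setminus0$, the variety $X$ is also
smooth at the points $(y,0)$ with $y\neq0$. We cover $X$ by the \emph{horn}
$\mathcal H$ and the \emph{exterior} $\mathcal E$:
$$
\mathcal H:=X\cap\{|y|\le3R|t|^2\},\qquad
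\mathcal E:=X\cap\{|y|\ge R|t|^2\}.
$$

\begin{lem}\label{metric}
The following hold near $0$.
\begin{enumerate}
\item If $p_i=(t_i^2u_i,t_i)\in\mathcal H$ and $0<|t_1|\le|t_2|$, then
$$
|p_1-p_2|\approx|t_1-t_2|+|t_1|^2|u_1-u_2|.
$$
\item The map $(v,t)\mapsto(\sigma(v,t^2),t)$ is a bi-Lipschitz homeomorphism
from $\mathcal E_0:=\{(v,t)\in\Gamma\times\C\mid|v|\ge R|t|^2\}$ onto
$\mathcal E$.
\item If $p_1\in X\setminus\mathcal E$ and $p_2\in X\setminus\mathcal H$, then
there is $p_3\in\mathcal H\cap\mathcal E$ with $|p_1-p_3|\lesssim|p_1-p_2|$.
\end{enumerate}
In particular, a map-germ on $X$ which is Lipschitz on $\mathcal H$ and on
$\mathcal E$ is Lipschitz.
\end{lem}

\begin{proof}
For (1), write $t_1^2u_1-t_2^2u_2=t_1^2(u_1-u_2)+(t_1^2-t_2^2)u_2$. The last
term is $O(|t_1-t_2|)$, because $|u_2|\le3R$. Statement (2) follows from Lemma
\ref{sigma}, applied to the map and to its inverse, since $t\mapsto t^2$ is
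Lipschitz near $0$.

For (3), let $p_i=(y_i,t_i)$. If $|t_1-t_2|\le|t_1|/10$, then
$$
|y_2|>3R(0.9)^2|t_1|^2>|y_1|+R|t_1|^2.
$$
So in any case $|t_1|^2\lesssim|p_1-p_2|$. It suffices to take
$p_3=(t_1^2u,t_1)$ with $u\in\partial M$.
\end{proof}

\begin{lem}\label{LNE}
The inner and the outer metrics of $(X,0)$ are equivalent.
\end{lem}

\begin{proof}
We must join $p_1$ to $p_2$ by a path of length $\lesssim|p_1-p_2|$. By Lemma
\ref{metric} we may suppose that both points lie in $\mathcal H$, or that both
lie in $\mathcal E_0$. Let $|t_1|\le|t_2|$.

In $\mathcal H$, first move $t$ from $t_2$ to $t_1$ along a segment, keeping
$u=u_2$. Then move $u$ from $u_2$ to $u_1$ along a shortest path in the compact
connected manifold $F\cap\{|u|\le3R\}$.

In $\mathcal E_0$, move $t$ in the same way, keeping $v=v_2$. Then join $v_2$
to $v_1$ inside $\Gamma\cap\{|v|\ge\min(|v_1|,|v_2|)\}$, using a radial segment
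and a shortest path in $\min(|v_1|,|v_2|)\,\Sigma$. Both paths have the
required length.
\end{proof}

Away from the horn there is no topology at small scales. We need this in the
following form.

\begin{lem}\label{flat}
Let $l\ge0$. There is a constant $\Lambda$ such that the inclusion
$Y\cap B(p,\delta)\subset Y\cap B(p,\Lambda\delta)$ is null-homotopic in each
of the following cases:
\begin{enumerate}
\item $Y=X$, the point $p=(y,t)\in X$ is near $0$, $|y|\ge2R|t|^2$ and
$0<\delta\le|y|/\Lambda$;
\item $Y=F\times\R^l$, $p=(u,z)\in Y$, $|u|\ge2R$ and
$0<\delta\le|u|/\Lambda$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\Sigma$ is a compact manifold, there is $c>0$ such that
$\Gamma\cap B(v,\delta)$ is contractible for $v\in\Gamma$ and
$0<\delta\le c|v|$. The same then holds for balls of these radii in the product
of $\Gamma$ with a Euclidean space. If $c$ is small, $|v|\le1$ and
$|v|\ge2R|t|^2$, then the inequality $|\tilde v|\ge R|\tilde t|^2$ holds for
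all $(\tilde v,\tilde t)$ in the Euclidean ball of radius $c|v|$ about $(v,t)$.
So (1) follows from Lemma \ref{metric} (2). In the same way (2) follows from
\eqref{end}.
\end{proof}

\section{Construction of the homeomorphisms}\label{construction}

In this section $(S,D)$ and $(S',D')$ are admissible pairs of the same
numerical type. Objects attached to the second pair carry a prime, and we use
the same $R$ for both.

\begin{lem}\label{phi}
There are an $S^1$-equivariant diffeomorphism $\kappa:\Sigma\to\Sigma'$ and a
homeomorphism $\varphi:F\to F'$ such that
\begin{equation}\label{phiend}
\varphi(\sigma(v,1))=\sigma'(\kappa(v),1)\qquad\text{for } v\in\Gamma,\
|v|\ge R,
\end{equation}
where $\kappa$ is extended to $\Gamma\to\Gamma'$ by positive homogeneity.
\end{lem}

\begin{proof}
Take the homeomorphism given by Proposition \ref{pairs}. The normal vector
bundle of a locally flat surface in a $4$-manifold is unique up to ambient
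isotopy \cite[\S 9.3]{freedmanquinn}, and $GL_2^+(\R)$ deformation retracts
onto $SO(2)$. So we may assume that the homeomorphism carries $U$ onto $U'$ by
an isomorphism of $SO(2)$-disc bundles. Such an isomorphism is induced by an
$S^1$-equivariant homeomorphism $\kappa_0:\Sigma\to\Sigma'$.

The homeomorphism $D\to D'$ covered by $\kappa_0$ is isotopic to a
diffeomorphism. Lifting this isotopy and smoothing the resulting bundle map, we
see that $\kappa_0$ is isotopic to an equivariant diffeomorphism $\kappa$.
Inserting the isotopy in a collar of $\partial M$ gives a homeomorphism
$M\to M'$ which equals $\kappa$ on the boundary. Extend it to $F$ by
\eqref{phiend}.
\end{proof}

Define $\Psi:\mathcal E\to\mathcal E'$ by
$$
\Psi(\sigma(v,t^2),t):=(\sigma'(\kappa(v),t^2),t).
$$
This map is $\C^*$-equivariant and is a diffeomorphism outside $0$. It is
bi-Lipschitz near $0$ by Lemma \ref{metric} (2). By homogeneity and
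\eqref{phiend},
\begin{equation}\label{Psi}
\Psi(t^2u,t)=(t^2\varphi(u),t)\qquad\text{for } |u|\ge R,\ t\ne0.
\end{equation}

The map $\varphi$ itself need not be smoothable, but one more dimension
removes the obstruction.

\begin{lem}\label{stable}
Let $Q$ be a closed smooth manifold of positive dimension. Then there is a
diffeomorphism $F\times Q\to F'\times Q$ which equals $\varphi\times\id$ on
$\{|u|\ge2R\}\times Q$.
\end{lem}

\begin{proof}
We recall the smoothing theory of Kirby and Siebenmann \cite[Essays I, IV and
V]{kirbysiebenmann}.

\vspace{2mm}

\emph{Suppose that two smooth structures on a manifold without boundary of
dimension $\ge5$ agree near a closed set. They are isotopic relative to that
set if the corresponding lifts of the stable tangent microbundle from $BTop$ to
$BO$ are homotopic relative to a neighbourhood of it. The only non-zero
homotopy group of $Top/O$ in degrees $\le6$ is $\pi_3=\Z/2$.}

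\vspace{2mm}

Consider on $F$ its own smooth structure and the one pulled back by $\varphi$.
They agree near $A=F\cap\{|u|\ge3R/2\}$. The only obstruction to a homotopy
relative to $A$ between the two stable lifts lies in
$$
H^3(F,A;\Z/2)\cong H^3(M,\partial M;\Z/2)\cong H_1(M;\Z/2).
$$
This group vanishes by Lemma \ref{complement}. Hence the lifts for the two
product structures on $F\times Q$ are homotopic relative to $A\times Q$. As
$\dim(F\times Q)\ge5$, these structures are isotopic relative to
$\{|u|\ge2R\}\times Q$.
\end{proof}

From now on we write $R$ for $2R$. So the diffeomorphisms of Lemma
\ref{stable} equal $\varphi\times\id$ for $|u|\ge R$.

\begin{prop}\label{lipschitz}
There is an $S^1$-equivariant bi-Lipschitz homeomorphism $h:(X,0)\to(X',0)$.
\end{prop}

\begin{proof}
Apply Lemma \ref{stable} with $Q=\R/\Z$. Let $\Phi:F\times\R\to F'\times\R$ be
the lift to the universal covers which equals $\varphi\times\id$ on the
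connected set $\{|u|\ge R\}\times\R$. It commutes with $s\mapsto s+1$, so
$$
\Phi(u,s)=(a(u,s),\,s+b(u,s))
$$
with $a$ and $b$ smooth and periodic in $s$. Therefore $a$ and $b$ are bounded
and Lipschitz on $\{|u|\le3R\}\times\R$.

Set $h=\Psi$ on $\mathcal E$. For $u\in F$ and small $t\ne0$ set
$$
h(t^2u,t):=(\tau^2a(u,s),\,\tau),\quad\text{where}\quad s=\frac1{|t|},\quad
\tau=\frac{t}{1+|t|\,b(u,s)}.
$$
By \eqref{Psi} the two definitions agree where both apply. In the coordinates
$(u,1/|t|,\arg t)$ the map $h$ is $\Phi\times\id$. Hence $h$ is
$S^1$-equivariant, and its inverse is obtained in the same way from
$\Phi^{-1}$ and $\Psi^{-1}$. By symmetry and Lemma \ref{metric}, it remains to
show that $h$ is Lipschitz on $\mathcal H$.

Clearly $h(p)\to0$ as $p\to0$. Let $p_i=(t_i^2u_i,t_i)\in\mathcal H$ with
$0<|t_1|\le|t_2|$, and let $s_i,a_i,b_i,\tau_i$ be the corresponding values.
We have
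$$
|t_1|^2|s_1-s_2|=\frac{|t_1|}{|t_2|}\,(|t_2|-|t_1|)\le|t_1-t_2|.
$$
With Lemma \ref{metric} (1) this gives
$$
|t_1|^2\big(|a_1-a_2|+|b_1-b_2|\big)\lesssim
|t_1|^2\big(|u_1-u_2|+|s_1-s_2|\big)\lesssim|p_1-p_2|.
$$
For bounded $b$ and small $t$, the function $t/(1+|t|b)$ is uniformly Lipschitz
in $t$, and its derivative in $b$ is $O(|t|^2)$. Consequently
\begin{align*}
|\tau_1-\tau_2|&\lesssim|t_1|^2|b_1-b_2|+|t_1-t_2|\lesssim|p_1-p_2|,\\
|\tau_1^2a_1-\tau_2^2a_2|&\lesssim|t_1|^2|a_1-a_2|+|\tau_1-\tau_2|
\lesssim|p_1-p_2|.\qedhere
\end{align*}
\end{proof}

\begin{prop}\label{semialgebraic}
The links of $X$ and $X'$ are diffeomorphic, and $(X,0)$ and $(X',0)$ are
semialgebraically homeomorphic.
\end{prop}

\begin{proof}
Apply Lemma \ref{stable} with $Q=S^1$, but now let the diffeomorphism act on
the coordinates $(u,t/|t|)$, keeping $|t|$ fixed. We get a diffeomorphism
$X\cap\{t\neq0\}\to X'\cap\{t\neq0\}$ which commutes with the action of
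$\R_{>0}\subset\C^*$. By \eqref{Psi} it equals $\Psi$ on $\mathcal E$, so it
extends to an $\R_{>0}$-equivariant diffeomorphism
$X\setminus0\to X'\setminus0$.

Every sphere centred at $0$ meets each orbit of $\R_{>0}$ in $X\setminus0$
once and transversally, and likewise for $X'$. Hence the links are
diffeomorphic. They are compact Nash manifolds, so they are Nash diffeomorphic
\cite{nash}. The $\R_{>0}$-equivariant extension of a Nash diffeomorphism of
the links is a semialgebraic homeomorphism $X\to X'$.
\end{proof}

Propositions \ref{lipschitz} and \ref{semialgebraic} give Theorem
\ref{threefolds} (1).

\section{Proof of the theorem for threefolds}\label{rigidity}

Now let $(S,D)$ and $(S',D')$ be any two admissible pairs. By Lemma \ref{LNE}
it suffices to prove Theorem \ref{threefolds} (2) for the outer metrics. We fix
a point $u_0\in F$ and, using Lemma \ref{complement}, a $2$-cycle $\zeta$ in
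$F$ which does not bound.

\begin{rem}\label{onto}
Every bi-Lipschitz embedding $F\times\R^l\to F'\times\R^l$ is onto. Indeed, its
image is closed because the source is complete, and open by invariance of
domain, and the target is connected.
\end{rem}

\begin{lem}\label{blowup}
If there is a definable bi-Lipschitz homeomorphism $h:(X,0)\to(X',0)$, then
there is a definable bi-Lipschitz homeomorphism $F\times\C\to F'\times\C$.
\end{lem}

\begin{proof}
For small $r>0$ set $\gamma(r)=(r^2u_0,r)$, and write
$h(\gamma(r))=(\eta(r),\tau(r))$. Then $|\eta(r)|+|\tau(r)|\approx r$.

\vspace{2mm}

\noindent\emph{Claim.} $|\eta(r)|\lesssim r^2$.

\vspace{2mm}

The cycle $\zeta_r=r^2\zeta\times\{r\}$ lies within distance $O(r^2)$ of
$\gamma(r)$. By \eqref{coordinates} it does not bound in $X\cap\{t\ne0\}$, and
so it does not bound in $X\cap B(\gamma(r),r)$. Suppose that
$|\eta(r)|/r^2\to\infty$ along a sequence $r\to0$. Then Lemma \ref{flat} (1)
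applies to $X'$ at the point $h(\gamma(r))$, with $\delta$ any fixed multiple
of $r^2$. Hence $h(\zeta_r)$ bounds within distance $O(r^2)$ of $h(\gamma(r))$.
Applying $h^{-1}$, we see that $\zeta_r$ bounds within distance $O(r^2)$ of
$\gamma(r)$. This contradiction proves the claim.

\vspace{2mm}

It follows that $|\tau(r)|\approx r$. By Monotonicity, $\tau(r)/r$ tends to
some $\lambda\in\C^*$. For $(u,z)\in F\times\C$ set
$$
p_r(u,z):=\big((r+r^2z)^2u,\ r+r^2z\big)\in X.
$$
Then
\begin{equation}\label{rescale}
\lim_{r\to0}\frac{p_r(u,z)-(0,r)}{r^2}=(u,z).
\end{equation}
Define
$$
G(u,z):=\lim_{r\to0}\frac{h(p_r(u,z))-(0,\tau(r))}{r^2}.
$$
For fixed $(u,z)$ the quotient is bounded, by the claim and the estimate
$|p_r(u,z)-\gamma(r)|\lesssim r^2$. So the limit exists by Monotonicity, and
$G$ is definable. By \eqref{rescale}, $G$ satisfies the same bi-Lipschitz
inequalities as $h$.

Write $h(p_r(u,z))=(t_r^2u_r,t_r)$ with $u_r\in F'$. Then $t_r/r\to\lambda$.
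Since $F'$ is closed, $G$ takes values in $\lambda^2F'\times\C$. We divide the
first component by $\lambda^2$ and apply Remark \ref{onto}.
\end{proof}

The next lemma cancels the Euclidean factor.

\begin{lem}\label{cancel}
Let $l\ge1$. If there is a definable bi-Lipschitz homeomorphism
$G:F\times\R^l\to F'\times\R^l$, then there is a definable bi-Lipschitz
homeomorphism $F\times\R^{l-1}\to F'\times\R^{l-1}$.
\end{lem}

\begin{proof}
Let $e\in\R^l$ be a unit vector, and write $G(u_0,se)=(c_1(s),c_2(s))$ for
$s\ge0$. The cycle $G(\zeta\times\{se\})$ does not bound in $F'\times\R^l$, and
it stays within a bounded distance of $G(u_0,se)$. By Lemma \ref{flat} (2),
$c_1$ is bounded.

The curve $c_2$ is definable and Lipschitz, so its derivative has a limit
$e'\in\R^l$ as $s\to\infty$. We have $e'\ne0$, because $c_1$ is bounded and
$|G(u_0,se)-G(u_0,0)|\approx s$. Define
$$
G_1(u,z):=\lim_{s\to\infty}\big(G(u,z+se)-(0,c_2(s))\big).
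$$
The expression is bounded in $s$, so the limit exists. The map $G_1$ is a
definable bi-Lipschitz embedding of $F\times\R^l$ in $F'\times\R^l$, and it is
onto by Remark \ref{onto}. For $a\in\R$ we have $c_2(s+a)-c_2(s)\to ae'$, and
therefore
$$
G_1(u,z+ae)=G_1(u,z)+(0,ae').
$$

Thus $G_1$ induces a definable bijection from the set of lines in
$F\times\R^l$ parallel to $e$ onto the set of lines in $F'\times\R^l$ parallel
to $e'$. It changes the distance between two lines by a bounded factor. With
this distance the two sets of lines are $F\times e^\perp$ and
$F'\times(e')^\perp$.
\end{proof}

\begin{lem}\label{smooth}
If $F$ and $F'$ are definably homeomorphic, then $S$ and $S'$ are
diffeomorphic.
\end{lem}

\begin{proof}
By semialgebraic triviality \cite[Chapter 9]{dries}, we may take $R$ so large
that the function $|u|$ is semialgebraically trivial over $[R,\infty)$, both on
$F$ and on $F'$. Let $P$ and $P'$ be the polyhedra of Whitehead triangulations
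of $M$ and $M'$. The one-point compactification of $F$ is a compact
semialgebraic set, by inverse stereographic projection. By Lemma
\ref{whitehead} it is semialgebraically homeomorphic to the polyhedron
$P\cup\mathrm{cone}(\partial P)$. The same holds for $F'$.

A definable homeomorphism $F\to F'$ extends to the one-point
compactifications. By the definable Hauptvermutung there is a PL homeomorphism
$$
P\cup\mathrm{cone}(\partial P)\longrightarrow
P'\cup\mathrm{cone}(\partial P').
$$
Since $\Sigma$ and $\Sigma'$ are not spheres, the vertices of the cones are the
only points at which these polyhedra are not PL manifolds. So the vertices
correspond to each other. The closure of the complement of a regular
neighbourhood of the vertex is PL homeomorphic to $P$, respectively $P'$. By
uniqueness of regular neighbourhoods \cite[Chapter 3]{rourkesanderson}, $P$ and
$P'$ are PL homeomorphic. Smoothings of PL manifolds are unique in dimension
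four \cite{munkres2, cerf}, so there is a diffeomorphism $M\to M'$.

Its restriction $\Sigma\to\Sigma'$ is a diffeomorphism between oriented circle
bundles over closed oriented surfaces of genus $\ge2$. By Waldhausen
\cite[Satz 10.1]{waldhausen}, any such map is isotopic to a fibre preserving
one. Since $\mathrm{Diff}(S^1)$ deformation retracts onto $O(2)$, it is further
isotopic to an isomorphism of $O(2)$-bundles. Hence it extends to a
diffeomorphism $U\to U'$ of the disc bundles, and $S=M\cup U$ is diffeomorphic
to $S'=M'\cup U'$.
\end{proof}

Suppose that $(X,0)$ and $(X',0)$ are definably bi-Lipschitz equivalent. Lemma
\ref{blowup}, followed by two applications of Lemma \ref{cancel}, gives a
definable homeomorphism $F\to F'$. By Lemma \ref{smooth}, $S$ and $S'$ are
diffeomorphic. Theorem \ref{threefolds} is proved.

\section{General dimension case}\label{generalcase}

Theorem \ref{threefolds} and Proposition \ref{existence} already answer
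Questions (A) and (B). To obtain Theorem \ref{maintheorem} we normalise the
threefolds, raise their dimension, and extend the homeomorphisms to the
ambient space.

We start with normalisation. The coordinate ring of the normalisation of $C$ is
$\mathcal A=\bigoplus_{d\ge0}H^0(S,dD)$. It is generated by $y$, $w$ and
finitely many homogeneous elements $f_i$ of degrees $d_i\ge2$. Each $f_i$ is a
homogeneous function on $C$ which is smooth outside $0$. As $C$ is a cone over
a compact manifold, $f_i$ is Lipschitz near $0$. Let $\hat X$ be the graph of
the map $(f_i(y,t^2))_i$ over $X$. The projection $\hat X\to X$ is a
semialgebraic homeomorphism. It is bi-Lipschitz near $0$, and it is an
isomorphism outside $0$. We use it to identify $\hat X$ with $X$.

The ring $\mathcal A[t]/(t^2-w)$ is free over the normal ring $\mathcal A$, so
it satisfies Serre's condition $(S_2)$. It is regular outside the origin. Hence
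it is normal, and it is the coordinate ring of $\hat X$. The group $\C^*$ acts
on $\hat X$, with weights $1$, $2$ and $2d_i\ge4$ on the coordinates $t$, $y$
and $f_i$.

Let $m=n-2\ge1$. For $p\in\hat X$ let $p_a$ denote its component of weight $a$.
For $e\in\C^m$ set $p\otimes e:=(p_a\otimes e^{\otimes a})_a$, so that
$(\lambda\cdot p)\otimes e=p\otimes(\lambda e)$. Define
$$
X[m]:=\{p\otimes e\mid p\in\hat X,\ e\in\C^m,\ |e|=1\}.
$$
The coordinates of $p\otimes e$ generate the ring of invariants of the action
$(p,e)\mapsto(\lambda\cdot p,\lambda^{-1}e)$ on $\hat X\times\C^m$. Thus $X[m]$
is the affine quotient of a normal variety, and so it is a normal variety. The
set $X[m]\setminus0$ is a bundle over $\PP^{m-1}$ with fibre
$\hat X\setminus0$, so it is smooth of dimension $n$.

Let $T=te\in\C^m$ be the component of weight one. The open set
$X[m]\cap\{T\ne0\}$ is identified with $F\times(\C^m\setminus0)$ by
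\begin{equation}\label{coordinatesm}
(u,T)\longmapsto\big(u\otimes T\otimes T,\ T,\
(f_i(u,1)\,T^{\otimes2d_i})_i\big).
\end{equation}

Any two points of $X[m]$ can be written as $p\otimes e$ and
$\tilde p\otimes\tilde e$, with unit vectors $e,\tilde e$ whose Hermitian
product is real and non-negative.

\begin{lem}\label{distance}
For such representatives,
$$
|p\otimes e-\tilde p\otimes\tilde e|\approx
|p-\tilde p|+|e-\tilde e|\,(|p|+|\tilde p|).
$$
\end{lem}

\begin{proof}
Let $c=\langle e,\tilde e\rangle\in[0,1]$. For each weight $a$,
$$
|p_a\otimes e^{\otimes a}-\tilde p_a\otimes\tilde e^{\otimes a}|^2
=c^a|p_a-\tilde p_a|^2+(1-c^a)(|p_a|^2+|\tilde p_a|^2).
$$
The right hand side is at least $\frac12|p_a-\tilde p_a|^2$, and
$1-c^a\approx1-c=\frac12|e-\tilde e|^2$. Now sum over $a$.
\end{proof}

\begin{prop}\label{general}
Theorem \ref{threefolds} holds with $X[m]$ and $X'[m]$ in place of $X$ and
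$X'$. In case (1) their links are diffeomorphic.
\end{prop}

\begin{proof}
(1) The map $h$ of Proposition \ref{lipschitz} is $S^1$-equivariant, so
$p\otimes e\mapsto h(p)\otimes e$ is well defined. It is bi-Lipschitz by Lemma
\ref{distance}.

Next apply Lemma \ref{stable} with $Q=S^{2m-1}$. Let the diffeomorphism act on
the coordinates $(u,T/|T|)$ of \eqref{coordinatesm}, keeping $|T|$ fixed. For
$|u|\ge R$ this is the map $p\otimes e\mapsto\Psi(p)\otimes e$. So it extends
to an $\R_{>0}$-equivariant diffeomorphism
$X[m]\setminus0\to X'[m]\setminus0$. As in Proposition \ref{semialgebraic}, the
links are Nash diffeomorphic and the germs are semialgebraically homeomorphic.

(2) We can join $\tilde p\otimes\tilde e$ to $p\otimes e$ by first moving
$\tilde e$ to $e$ along a great circle, and then moving $\tilde p$ to $p$ in
$X$. By Lemmas \ref{LNE} and \ref{distance}, the inner and the outer metrics of
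$X[m]$ are therefore equivalent near $0$.

Lemma \ref{flat} (1) also holds for $X[m]$ at $p\otimes e$, with a larger
$\Lambda$. Indeed, let $\delta\le|y|/\Lambda$. By Lemma \ref{distance}, each
point of $X[m]\cap B(p\otimes e,\delta)$ can be written as
$\tilde p\otimes\tilde e$ with
$$
\langle e,\tilde e\rangle>0,\qquad |p-\tilde p|\lesssim\delta,\qquad
|e-\tilde e|\lesssim\delta/|p|.
$$
This expression is unique and depends continuously on the point. We move
$\tilde e$ to $e$ along a great circle and then apply Lemma \ref{flat} (1) in
$X$. The whole homotopy stays within distance $O(\delta)$ of $p\otimes e$.

Now let $h:(X[m],0)\to(X'[m],0)$ be definable and bi-Lipschitz. We follow the
proof of Lemma \ref{blowup}. Fix a unit vector $e$. For
$(u,z)\in F\times\C^m$ let $p_r(u,z)$ be the point \eqref{coordinatesm} with
$T=re+r^2z$, and let $\gamma(r)=p_r(u_0,0)$ and $\zeta_r=p_r(\zeta,0)$. Since
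$2d_i\ge4$,
$$
\lim_{r\to0}\frac{p_r(u,z)-(0,re,0)}{r^2}=(u\otimes e\otimes e,\,z,\,0).
$$
The cycle $\zeta_r$ does not bound in $X[m]\cap\{T\ne0\}$. So the argument of
the Claim shows that the component of weight two of $h(\gamma(r))$ is $O(r^2)$.
Its component $\tau(r)$ of weight one then satisfies
$\tau(r)/r\to\lambda\in\C^m\setminus0$. The limit of
$r^{-2}\big(h(p_r(u,z))-(0,\tau(r),0)\big)$ is a definable bi-Lipschitz
embedding of $F\times\C^m$ into
$$
\{(u'\otimes\lambda\otimes\lambda,\,z',\,0)\mid u'\in F',\ z'\in\C^m\},
$$
which is a linear copy of $F'\times\C^m$. It is onto by Remark \ref{onto}. We
apply Lemma \ref{cancel} $2m$ times, and then Lemma \ref{smooth}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{maintheorem}]
Take the pairs $(S_j,D_j)$ of Proposition \ref{existence}. Place the varieties
$Y_j=X(S_j,D_j)[n-2]$ in a common space $\C^a$, and set
$X_j=Y_j\times\{0\}\subset\C^a\times\C^a$. Proposition \ref{general} gives (3)
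and the assertion about the links. It also gives a bi-Lipschitz homeomorphism
and a semialgebraic homeomorphism $(Y_i,0)\to(Y_j,0)$.

These become ambient by the graph construction used in \cite[\S 3]{klps}. Let
$h$ be either of them, restricted to a small compact semialgebraic
neighbourhood of $0$. Extend $h$ and $h^{-1}$ to maps
$\alpha,\beta:\C^a\to\C^a$. In the first case we take Lipschitz extensions,
coordinate by coordinate. In the second case we take continuous semialgebraic
extensions \cite[Chapter 8]{dries}. The composite of the two shears
$$
(x,x')\mapsto(x,\,x'+\alpha(x)),\qquad (x,x')\mapsto(x-\beta(x'),\,x')
$$
sends $(x,0)$ to $(0,h(x))$ for $x\in Y_i$ near $0$. Followed by the exchange
of the two factors, it carries $(X_i,0)$ onto $(X_j,0)$. It is a bi-Lipschitz
homeomorphism of $\C^{2a}$ in the first case and a semialgebraic homeomorphism
in the second. This proves (1) and (2).
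\end{proof}

\end{document}
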